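\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\YC{Y_{\C}}
\def\pa{\partial}
\def\id{\mathrm{id}}

\title[Zermelo navigation and analytic ergodic Finsler spheres]
      {Zermelo navigation and real-analytic ergodic Finsler spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 Starting from Zermelo navigation on the round sphere under Killing winds, we
 show that Katok's ergodic Finsler spheres can be made real-analytic. For every
 $n \geqslant 2$ we construct analytic Finsler metrics on $S^n$ with exactly
 $2\lfloor (n+1)/2 \rfloor$ closed geodesics and a weakly mixing geodesic flow.
 They approximate every Randers metric of constant flag curvature $1$ in the
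 analytic topology.
\end{abstract}

\maketitle

%-----------------------------------------------------------------------------

\section{Introduction}

\subsection{Purpose}

This paper has three aims.

The main one is to decide whether Katok's ergodic Finsler spheres exist in the
real-analytic category. In 1973 Katok \cite{K73} perturbed the round metric of
$S^n$ in two steps. The first step produces metrics with only
$2\lfloor (n+1)/2 \rfloor$ closed geodesics; see also \cite{Zi83}. In the
language of Bao--Robles--Shen \cite{BRS04}, it is Zermelo navigation under a
Killing wind, and by their classification such navigation yields all Randers
metrics of constant flag curvature $1$ on $S^n$. These metrics are analytic and
integrable. The second step is an infinite sequence of conjugations in the
style of \cite{AK70}. It makes the geodesic flow ergodic, but it yields only a
$C^\infty$ metric.

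Whether constructions of this kind can be carried out analytically is a well
known problem; see Herman \cite[Question 3.1]{H98} and Fayad--Katok
\cite[\S 7]{FK04}. It has been done for volume preserving maps of tori and odd
spheres \cite{BK19, FK14}. Berger \cite{B22, B24} and Delaporte
\cite{D25, D26} have done it for area preserving maps of the cylinder, the disc
and the $2$-sphere. We know of no analytic version of Katok's ergodic metrics
in the literature, in any dimension. Bernoulli geodesic flows on spheres are
produced by a different, hyperbolic mechanism; they can be analytic on $S^2$
\cite{BG89} and smooth on $S^n$ \cite{BGR26}.

We prove that every Randers metric of flag curvature $1$ on $S^n$ is a limit of
analytic Finsler metrics which have exactly $2\lfloor (n+1)/2 \rfloor$ closed
geodesics and a weakly mixing, hence ergodic, geodesic flow. The convergence is
uniform on a fixed complex neighborhood of the unit cotangent bundle. This is
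Theorem \ref{main} in \S 6.1.

Our second aim is to give coordinates in which navigation under all the winds
of a maximal torus is linear, at complex points as well as real ones. The winds
and the round geodesic flow generate a torus of dimension
$\lfloor (n+1)/2 \rfloor + 1$, which is less than $n$ once $n \geqslant 4$.
The missing action variables are therefore singular and, in the complex domain,
multivalued. Proposition \ref{chart} shows that all singularities lie on the
zero set of one polynomial $P$ in the actions, and that the monodromy lies in
an explicit group $\Gamma$ of reflections and translations.

The third aim is an approximation theorem, Proposition \ref{approx}. It
replaces Katok's conjugations by maps that commute with $\Gamma$, equal the
identity near $\{P=0\}$, and are as nearly holomorphic as we wish on any given
compact set.

\subsection{Summary of contents}

Section 2 describes navigation on the round sphere in terms of contact forms.
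The complex coordinates are built in \S 3. In \S 4 we construct smooth
conjugations that mix the geodesics of a rational wind, and in \S 5 we
approximate them. Section 6 contains the main theorem. Section 7 draws a
consequence and extends the theorem to real and complex projective spaces. A
lemma from complex analysis is proved in the Appendix (\S 8). The spaces
covered are listed below.

\begin{center}
\begin{tabular}{|c|c|c|}
 \hline
 Space & Dimension of the torus & Closed geodesics \\
 \hline
 $S^{2m}$, $\R P^{2m}$ \ $(m \geqslant 1)$ & $m+1$ & $2m$ \\
 $S^{2m-1}$, $\R P^{2m-1}$ \ $(m \geqslant 2)$ & $m+1$ & $2m$ \\
 $\C P^{m-1}$ \ $(m \geqslant 3)$ & $m$ & $m(m-1)$ \\
 \hline
\end{tabular}
\end{center}

\subsection{Sources of the ideas}

Alternating a change of wind with a conjugation, and building the conjugation
by permuting boxes, are Katok's ideas \cite{K73}. The use of Baire's theorem
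follows Fathi--Herman \cite{FH77}. Three ideas are due to Berger
\cite{B22, B24}, partly with Turaev \cite{BT22}: generating Hamiltonian maps by
twists and shears, making the twists small on a prescribed complex set by Runge
approximation, and absorbing the error into a deformation of the complex
structure. Our action variables are the classical ones attached to a chain of
subgroups \cite{T81}, and identity (\ref{nash}) comes from Nash \cite{N54}.

%-----------------------------------------------------------------------------

\section{Zermelo navigation on the round sphere}

\subsection{Finsler metrics as contact forms}

Finsler metrics are always strongly convex. We call one analytic if it is
real-analytic off the zero section. Closed geodesics are counted as periodic
orbits of the geodesic flow. The dot denotes the standard bilinear product,
also on complex vectors. Let
\[
 Y := \{ (x,p) \in \R^{n+1} \times \R^{n+1} :
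          x \cdot x = p \cdot p = 1, \ x \cdot p = 0 \}, \qquad
 \alpha := p \cdot dx .
\]
This is the round unit cotangent bundle. A Finsler metric $F$ is determined by
the restriction $H$ of its dual norm to $Y$. The Legendre transform and radial
projection identify the geodesic flow of $F$ with the Reeb flow of $\alpha/H$,
and the Liouville measure with the contact volume. Any analytic function that
is $C^2$-close to such an $H$ comes from an analytic Finsler metric.

\subsection{Killing winds}

Put $m := \lfloor (n+1)/2 \rfloor$ and split $\R^{n+1}$ orthogonally as
$E_0 \oplus E_1 \oplus \dots \oplus E_m$. Here $E_1, \dots, E_m$ are planes,
while $E_0$ is a line if $n$ is even and zero if $n$ is odd. Let $X_k$ be the
infinitesimal rotation of $E_k$, and let $\mu_k := p \cdot X_k$.

For $a \in (-1,1)^m$, let $F_a$ solve Zermelo's problem under the wind
$W_a := \sum a_k X_k$. Up to isometry these are all the Randers metrics of
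constant flag curvature $1$ on $S^n$ \cite{BRS04}. The unit ball of $F_a$ is
the round unit ball translated by $W_a$, so its dual norm is
$|p| + p \cdot W_a$. Thus $F_a$ corresponds to
\[
 H_a := 1 + \sum a_k \mu_k , \qquad \alpha_a := \alpha / H_a .
\]

\subsection{Complexification}

Set $w := (x-ip)/\sqrt2$ and $w^* := (x+ip)/\sqrt2$, and let $x$ and $p$ become
complex. We obtain the complex manifold
\[
 \YC := \{ (w,w^*) \in \C^{2n+2} :
           w \cdot w = w^* \cdot w^* = 0, \ w \cdot w^* = 1 \}, \qquad
 \alpha = -i \, w^* \cdot dw .
\]
The group $O(n+1,\C)$ acts transitively and preserves $\alpha$, so $\alpha$ is
a holomorphic contact form. The manifold $Y$ is the fixed set of
$\sigma(w,w^*) := (\overline{w^*}, \overline w)$. The function
\[
 \rho := |w|^2 + |w^*|^2 = 2 + |w - \overline{w^*}|^2
\]
is proper and strictly plurisubharmonic. The {\it tubes}
$U_R := \{ \rho \leqslant R \}$, $R>2$, are compact neighborhoods of $Y$, and
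they shrink to $Y$ as $R \to 2$.

For an oriented orthonormal basis $e, e'$ of $E_k$, put
$f_k := (e - ie')/\sqrt2$. Write
\[
 w = y_0 + \sum (C_k f_k + D_k \bar f_k), \qquad
 w^* = y_0^* + \sum (C_k^* \bar f_k + D_k^* f_k),
\]
with $y_0, y_0^* \in E_0 \otimes \C$. Then $\mu_k = C_k C_k^* - D_k D_k^*$.

\subsection{Closed geodesics}

The contact Hamiltonians $1, \mu_1, \dots, \mu_m$ generate a torus
$\mathcal T$, which preserves $\alpha$ and acts by
\[
 y_0 \mapsto e^{i\theta} y_0, \qquad
 C_k \mapsto e^{i(\theta + \psi_k)} C_k, \qquad
 D_k \mapsto e^{i(\theta - \psi_k)} D_k .
\]
The Reeb flow of $\alpha_a$ is the subgroup $(\theta,\psi) = (s, sa)$. We call
$a$ {\it nonresonant} if $1, a_1, \dots, a_m$ are linearly independent over
$\mathbb Q$. Let $\mathcal O \subset Y$ be the union of the $2m$ circles on
which $w$ is a multiple of some $f_k$ or $\bar f_k$.

\begin{lemma}[\cite{K73, Zi83}]\label{katok}
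 If $a$ is nonresonant, the Reeb flow of $\alpha_a$ is dense in $\mathcal T$.
 Its periodic orbits are the circles of $\mathcal O$. They are elliptic, and
 all their iterates are nondegenerate.
\end{lemma}

{\it Proof}: Density is Kronecker's theorem. The frequencies $1$ and
$1 \pm a_k$ are pairwise incommensurable, so on a periodic orbit only one of
the coordinates $y_0, C_k, D_k$ is nonzero. It cannot be $y_0$, because
$w \cdot w = 0$. If it is $C_k$, then $w \cdot w = 0$ determines $D_k$ nearby.
The remaining coordinates parametrize a transversal, and the return map rotates
each of them by an irrational multiple of $2\pi$. The case of $D_k$ is the
same. \qed

%-----------------------------------------------------------------------------

\section{Complex action--angle charts}

\subsection{The model space}

Let $k_0 := 1$ if $n$ is even and $k_0 := 2$ if $n$ is odd. Introduce $n$
angles and $n$ actions,
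\[
 q = (\theta_{k_0}, \dots, \theta_m, \psi_1, \dots, \psi_m), \qquad
 I = (L_{k_0}, \dots, L_m, \mu_1, \dots, \mu_m).
\]
By convention $L_0 := 0$ if $n$ is even, and $L_1 := \mu_1$ if $n$ is odd. The
model space is $Z := \C^n \times \C P^{n-1}$, with points $(q,[I])$ and complex
conjugation $\sigma$. Let $\Gamma$ be the group generated by
\begin{itemize}
 \item the translations of $q$ by the lattice $\Lambda_0 := \frac{\pi}{2}\Z^n$;
 \item the reflections $(\theta_k, L_k) \mapsto (-\theta_k, -L_k)$, for
       $k_0 \leqslant k < m$.
\end{itemize}
We call a closed $\Lambda_0$-invariant subset of $Z$ {\it cocompact} if its
image in $Z/\Lambda_0$ is compact. Define
\begin{gather*}
 P(I) := \prod_{k=k_0}^m L_k^2 \,
         \big( L_k^2 - (L_{k-1} + \mu_k)^2 \big)
         \big( L_k^2 - (L_{k-1} - \mu_k)^2 \big), \\
 \Delta := \{ [I] : I \text{ is real and } L_k > |L_{k-1}| + |\mu_k|
              \text{ for } k_0 \leqslant k \leqslant m \}.
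\end{gather*}
The polynomial $P$ is homogeneous and $\Gamma$-invariant. It is positive on the
open convex polytope $\Delta$ and zero on its boundary.

Let $y_k, y_k^*$ be the projections of $w, w^*$ to
$(E_0 \oplus \dots \oplus E_k) \otimes \C$. On $\YC$ put
\[
 L_k^2 := (y_k \cdot y_k^*)^2 - (y_k \cdot y_k)(y_k^* \cdot y_k^*),
 \qquad k_0 \leqslant k \leqslant m ,
\]
so that $L_m^2 = 1$. Since $P$ is even in each of these $L_k$, it becomes a
polynomial function on $\YC$. Near each point where $P \ne 0$ we now construct
holomorphic functions $(q,I)$ with $L_m = 1$ and $\alpha = I \cdot dq$.

\subsection{Removing one plane}

Drop the index $m$, and write $w = y + Cf + D\bar f$ and
$w^* = y^* + C^* \bar f + D^* f$. Put $c_+ := CC^*$, $c_- := DD^*$ and
$\mu := c_+ - c_-$. The equations of $\YC$ read
\[
 y \cdot y = -2CD, \qquad y^* \cdot y^* = -2C^*D^*, \qquad
 y \cdot y^* = 1 - c_+ - c_- .
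\]
Hence $\ell^2 := (y \cdot y^*)^2 - (y \cdot y)(y^* \cdot y^*) = L_{m-1}^2$
satisfies
\begin{equation}\label{cpm}
 4 c_\pm = (1 \pm \mu)^2 - \ell^2 .
\end{equation}
The factor of $P$ with $k=m$ is therefore $16 c_+ c_-$, so $C, C^*, D, D^*$ are
nonzero. Define $\theta_m = \theta$ and $\psi_m = \psi$, modulo $\pi/2$, by
\[
 e^{4i\theta} = \frac{CD}{C^*D^*}, \qquad e^{4i\psi} = \frac{CD^*}{C^*D} .
\]
For nonvanishing functions $A$ and $A^*$ we have
\begin{equation}\label{polar}
 -i A^* dA = AA^* \, \tfrac{1}{2i} \, d\log (A/A^*) - \tfrac i2 \, d(AA^*) .
\end{equation}
We apply this to each term of $\alpha$. The exact parts add up to a multiple of
$d(w \cdot w^*) = 0$.

If $n=2$, then $y$ and $y^*$ are scalars with $(y/y^*)^2 = e^{4i\theta}$. So
$\alpha = d\theta + \mu \, d\psi$, as desired.

If $n \geqslant 3$, let $(\YC', \alpha')$ be the analog of $(\YC,\alpha)$ for
$E_0 \oplus \dots \oplus E_{m-1}$. Suppose that
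\[
 y = A w' + B w'^*, \qquad y^* = A^* w'^* + B^* w', \qquad
 (w',w'^*) \in \YC' .
\]
Then $AB = -CD$ and $A^*B^* = -C^*D^*$, so the four coefficients are nonzero.
We may take $\ell = AA^* - BB^*$. With $e^{4i\chi} := AB^*/(A^*B)$, formula
(\ref{polar}) gives
\begin{equation}\label{step}
 \alpha = d\theta + \mu \, d\psi + \ell \, (d\chi + \alpha') .
\end{equation}
\begin{itemize}
 \item For $n=3$, take $(w',w'^*) = (f_1, \bar f_1)$. Then $\alpha' = 0$ and
       $\ell = \mu_1$, and we set $\psi_1 := \chi$.
 \item For $n \geqslant 4$, the condition $P \ne 0$ gives $\ell \ne 0$. Thus
       $y$ and $y^*$ span a nondegenerate plane, and we take $w', w'^*$ on its
       two null lines. Replacing them by $tw', t^{-1}w'^*$ multiplies
       $e^{4i\chi}$ by $t^{-4}$, so we can arrange that $\chi = 0$.

       We have $y \wedge y^* = \ell \, w' \wedge w'^*$. So for $k<m$ the
       functions $\mu_k$ and $L_k^2$ equal $\ell$ and $\ell^2$ times their
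       values at $(w',w'^*)$. In particular $P(w',w'^*) \ne 0$, and by
       induction $\alpha' = I' \cdot dq'$. We take $q'$ and $\ell I'$ as the
       remaining angles and actions.
\end{itemize}
In both cases (\ref{step}) says that $\alpha = I \cdot dq$. The local maps
$(q,[I])$ so obtained, and their $\Lambda_0$-translates, will be called
{\it charts}. They are local biholomorphisms because $\alpha$ is a contact
form.

\subsection{The ambiguity of the charts}

Consider two symmetries of $\YC$, keeping $(w',w'^*)$ fixed.
\begin{itemize}
 \item[(1)] The map $(w,w^*) \mapsto (iw, -iw^*)$ changes neither $I$ nor $q$
            modulo $\Lambda_0$.
 \item[(2)] The map $(w,w^*) \mapsto (w^*,w)$ exchanges $C$ with $D^*$, $D$
            with $C^*$, $A$ with $B^*$, and $B$ with $A^*$. It changes the sign
            of $\theta_m$ and of every action except $L_m$, and it changes
            nothing else.
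\end{itemize}
For $n \geqslant 4$, the normalized pair $(w',w'^*)$ is unique up to these same
two symmetries of $\YC'$. The first has no effect on the chart. The second also
changes the sign of $\ell$, so its net effect is the reflection of
$(\theta_{m-1}, L_{m-1})$. By induction, the germs of charts at a point form a
single $\Gamma$-orbit. The formulas also show that $\sigma \circ \pi \circ
\sigma$ is a chart whenever $\pi$ is.

\subsection{The real points}

Let $Y^\circ := Y \setminus \{P=0\}$. At a point of $Y^\circ$ we have
$c_\pm > 0$ and $|\mu| \leqslant 1$, so (\ref{cpm}) gives $|\ell| + |\mu| < 1$.
For $n \geqslant 4$ we may take $w'^* = \overline{w'}$ and $\ell > 0$. By
induction there is a chart with values in $\R^n \times \Delta$, and it is
unique up to $\Lambda_0$. The resulting local diffeomorphism
$Y^\circ \to (\R^n/\Lambda_0) \times \Delta$ is proper, because it preserves
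$P$. It is therefore a finite covering.

Next we check that $Y^\circ$ is connected. Choose $\theta$ and $\psi$ so that
$C = \sqrt{c_+} \, e^{i(\theta+\psi)}$ and
$D = \sqrt{c_-} \, e^{i(\theta-\psi)}$.
\begin{itemize}
 \item If $n=2$, then $y = i e^{i\theta} (4c_+c_-)^{1/4}$, after adding $\pi$
       to both $\theta$ and $\psi$ if necessary. So $Y^\circ$ is parametrized
       by $\theta$, $\psi$ and $\mu \in (-1,1)$.
 \item If $n \geqslant 3$, then since $AB = -CD$ we can adjust the phase of
       $w'$ to get
       \[
        2y = e^{i\theta} \Big( \sqrt{(1+\ell)^2 - \mu^2} \; w'
                     - \sqrt{(1-\ell)^2 - \mu^2} \; \overline{w'} \Big).
       \]
       For $n=3$, $w'$ runs over the circle $e^{i\R} f_1$ and
       $|\ell| + |\mu| < 1$. For $n \geqslant 4$, $w'$ runs over $Y'^\circ$
       and $0 < \ell < 1 - |\mu|$.
\end{itemize}
Every such choice of parameters gives a point of $Y^\circ$, and by induction
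the parameter set is connected. Since $\Delta$ is contractible, our covering
corresponds to a sublattice $\Lambda \subset \Lambda_0$ of finite index.

\subsection{Summary}

Let $\mathfrak t \subset \R^n$ be the coordinate subspace of
$(\theta_m, \psi_1, \dots, \psi_m)$, and put $\hat a := (1,a) \in \mathfrak t$.

\begin{proposition}\label{chart}
 The charts have the following properties.
 \begin{itemize}
  \item[(a)] They are local biholomorphisms from $\YC \setminus \{P=0\}$ to
             $Z$. Their germs at each point form one $\Gamma$-orbit, and the
             family of charts is stable under conjugation by $\sigma$.
  \item[(b)] With the normalization $L_m=1$, we have $\alpha = I \cdot dq$,
             $H_a = \hat a \cdot I$ and $P = P(I)$. The vector $I$ is bounded
             on each tube.
  \item[(c)] The set $Y^\circ$ has full measure in $Y$ and is disjoint from
             $\mathcal O$. The charts identify it with
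             $(\R^n/\Lambda) \times \Delta$, on which $\mathcal T$ acts by the
             translations in $\mathfrak t$.
 \end{itemize}
\end{proposition}

On $Z_a := \{ \hat a \cdot I \ne 0 \} \subset Z$ we accordingly write
\[
 \alpha_a := \frac{I \cdot dq}{\hat a \cdot I}, \qquad
 P_a := P \Big( \frac{I}{\hat a \cdot I} \Big) .
\]
Since $\sum |\mu_k| \leqslant L_m$ on $\overline\Delta$, the set
$\R^n \times \overline\Delta$ lies in $Z_a$.

%-----------------------------------------------------------------------------

\section{Mixing the geodesics of a rational wind}

Throughout \S 4 and \S 5, the vector $a$ is rational.

\subsection{Adapted coordinates}

Choose a basis $b_0, \dots, b_{n-1}$ of $\Lambda_0$ such that $b_0$ is a
positive multiple of $\hat a$ and $b_1 \in \mathfrak t$. Write
$q = t \hat a + \sum_{i \geqslant 1} \varphi_i b_i$ and
$\xi_i := (b_i \cdot I)/(\hat a \cdot I)$. Then
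\[
 Z_a = \{ (t,\varphi,\xi) \} = \C \times \C^{n-1} \times \C^{n-1}, \qquad
 \alpha_a = dt + \xi \cdot d\varphi .
\]
In these coordinates $\Gamma$ acts by real affine maps, $P_a$ is a real
polynomial in $\xi$, and $\Delta$ is a bounded convex open subset of
$\R^{n-1}$.

By a {\it Hamiltonian} we mean a smooth function $h(\varphi,\xi)$ with period
$1$ in each $\varphi_i$. Its vector field $X$ is defined by $\alpha_a(X) = h$
and $\iota_X d\alpha_a = -dh$, that is,
\[
 \dot t = h - \xi \cdot \pa_\xi h, \qquad \dot\varphi = \pa_\xi h, \qquad
 \dot\xi = -\pa_\varphi h .
\]
The flow preserves $\alpha_a$ and commutes with $\Lambda_0$. It commutes with
$\Gamma$ if $h$ is $\Gamma$-invariant.

Let $\mathcal H$ be the group generated by the flows of the real Hamiltonians
that vanish for $\xi$ outside a compact subset of $\Delta$. By Proposition
\ref{chart}(c), $\mathcal H$ acts on $Y$. It preserves the normalized contact
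volume $\nu_a$ of $\alpha_a$. Let $\tau \in \mathcal T$ be the translation by
$b_1/2$.

\subsection{A mixing lemma}

\begin{lemma}\label{mix}
 Given a finite set of continuous real functions on $Y$ and $\varepsilon>0$,
 there is $\kappa \in \mathcal H$ such that, for all $\eta, \eta'$ in the set,
 \[
  \Big| \int \eta(\kappa \tau z) \, \eta'(\kappa z) \, d\nu_a(z)
        - \int \eta \, d\nu_a \int \eta' \, d\nu_a \Big| < \varepsilon .
 \]
\end{lemma}

{\it Proof}: The measure $\nu_a$ is the product of Haar measure on
$\R^n/\Lambda$ and normalized Lebesgue measure on $\Delta$. Take a convex open
set $\Delta' \Subset \Delta$ and a fine cubical grid. Let
$Q_1, \dots, Q_r \subset \Delta$ be the open cubes that meet $\Delta'$, with
centers $\xi^1, \dots, \xi^r$ and common measure $|Q|$. Any two are joined by a
chain of these cubes in which neighbors share a face. Below, $\approx$ denotes
an error that becomes arbitrarily small if we first enlarge $\Delta'$ and then
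refine the grid.
\begin{itemize}
 \item {\it Exchanging two boxes.} Let $A \subset \R/\Z$ be an arc, and let
  $Q, Q'$ be adjacent in the direction $\xi_i$. Up to a null set,
  $\{ \varphi_1 \in A, \ \xi \in Q \cup Q' \}$ is the product of a rectangle in
  the $(\varphi_i,\xi_i)$-plane with a box in the other variables
  $\varphi, \xi$. Fill the rectangle minus its center by smooth nested
  centrally symmetric curves, and let $\mathcal A$ be the enclosed area. The
  flow of $\mathcal A$ has period $1$ on the rectangle, so the time-one map of
  $\mathcal A/2$ is the central symmetry.

  Multiply $\mathcal A/2$ by a cutoff function of $\mathcal A$ and by a cutoff
  function on the box, both equal to $1$ outside sets of small measure. We get
  an element of $\mathcal H$, supported over $A \times \overline{Q \cup Q'}$,
  which exchanges the parts over $Q$ and $Q'$ up to arbitrarily small measure.
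  Products of these realize any permutation of the cubes over $A$, with
  arbitrarily small error.

 \item {\it Making the actions independent.} Cut the $\varphi_1$-circle into
  consecutive equal arcs $A_1, \dots, A_{2r}$, so that $\tau$ exchanges $A_s$
  with $A_{r+s}$. Choose $\kappa_1 \in \mathcal H$ which is the identity over
  $A_1, \dots, A_r$, and which realizes $Q_j \mapsto Q_{j+s \bmod r}$ over
  $A_{r+s}$. Let $M_{ij}$ be the set of $z$ for which $\kappa_1 \tau z$ lies
  over $Q_i$ and $\kappa_1 z$ lies over $Q_j$. Then each $\nu_a(M_{ij})$ is as
  close as we wish to $|Q|/r$.

 \item {\it Making the angles independent.} For
  $\omega_1, \dots, \omega_r \in \R^n/\Lambda$, consider the map that
  translates $q$ by $\omega_i$ over $Q_i$. Off a set of arbitrarily small
  measure it agrees with some $\kappa_2 \in \mathcal H$: use a Hamiltonian
  $u(\xi)$ that is a suitable affine function on most of each cube. For
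  $\kappa := \kappa_2 \kappa_1$, the first integral in the lemma is
  $\approx \sum_{i,j} N_{ij}$, uniformly in $\omega$, where
  \[
   N_{ij} := \int_{M_{ij}}
     \eta \big( q(\kappa_1 \tau z) + \omega_i, \xi^i \big) \,
     \eta' \big( q(\kappa_1 z) + \omega_j, \xi^j \big) \, d\nu_a(z)
     = O(r^{-2}).
  \]
  Choose the $\omega_i$ independently according to Haar measure. For $i \ne j$
  the mean of $N_{ij}$ is
  $\nu_a(M_{ij}) \, \bar\eta(\xi^i) \, \bar\eta'(\xi^j)$, where the bar denotes
  the average over $q$. The terms with $i=j$ contribute $O(1/r)$. Since
  $r|Q| \approx 1$, the mean of $\sum N_{ij}$ is
  $\approx \int \eta \, d\nu_a \int \eta' \, d\nu_a$. Terms with disjoint index
  sets are independent, so the variance is $O(r^3 \cdot r^{-4})$. Hence some
  choice of $\omega$ works. \qed
\end{itemize}

%-----------------------------------------------------------------------------

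\section{Approximation by almost holomorphic maps}

\subsection{Twists and shears}

The time-one map of a Hamiltonian $u(\xi)$, and the time $s$ map of a
Hamiltonian $v(\varphi)$, are
\begin{align*}
 T_u(t,\varphi,\xi) &=
     (t + u - \xi \cdot \nabla u, \ \varphi + \nabla u, \ \xi), \\
 V_v^s(t,\varphi,\xi) &= (t + sv, \ \varphi, \ \xi - s \nabla v).
\end{align*}
If $u$ is a polynomial and $v$ a trigonometric polynomial, both real and
$\Gamma$-invariant, these are holomorphic automorphisms of $Z_a$. They preserve
$\alpha_a$ and commute with $\Gamma$ and $\sigma$.

\subsection{Small invariant shears suffice}

Put $\Delta_c := \{ \xi \in \Delta : P_a(\xi) > c \}$, and fix $\delta > 0$.
Then $\Delta_{4\delta} \Subset \Delta_{3\delta} \Subset \Delta$. For each real
$\Gamma$-invariant trigonometric polynomial $v$, let a number $s_v > 0$ be
given. We assume it is so small that
$\Delta_{4\delta} + s\nabla v(\varphi) \subset \Delta_{3\delta}$ for real
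$\varphi$ and $|s| \leqslant s_v$. Let $\mathcal G$ be the group of
diffeomorphisms of $\R^n \times \Delta$ generated by the maps
\[
 V_v^{-s} \, T_u \, V_v^s , \qquad
 u \in C_c^\infty(\Delta_{4\delta}), \quad |s| \leqslant s_v .
\]
All of them are the identity outside $\R^n \times \Delta_{3\delta}$.

\begin{lemma}\label{generate}
 However small the numbers $s_v$ are, the uniform closure of $\mathcal G$
 contains the flow of every real Hamiltonian that vanishes for $\xi$ outside a
 compact subset of $\Delta_{4\delta}$.
\end{lemma}

{\it Proof}: Let $\mathfrak g$ be the set of real Hamiltonians, supported over
$\overline{\Delta_{3\delta}}$, whose flows lie in the closure. It is a vector
space by the Lie--Trotter formula. It is closed under $C^2$ limits, and stable
under composition with elements of $\mathcal G$.

For $u \in C_c^\infty(\Delta_{4\delta})$, put
$\pa_u := \nabla u(\xi) \cdot \pa_\varphi$. The space $\mathfrak g$ contains
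$u \circ V_v^s$ for $|s| \leqslant s_v$. Differentiating at $s=0$ gives
$\pa_u v \in \mathfrak g$. Differentiating $h \circ T_{su}$ shows that
$\pa_u \mathfrak g \subset \mathfrak g$.

Fix $\lambda \in \Z^{n-1} \setminus \{0\}$ and put
$e_\lambda := e^{2\pi i \lambda \cdot \varphi}$. The group $\Gamma$ permutes
these characters, because its reflections preserve $\Lambda_0$ and fix
$\hat a$. Let $v$ be the sum of the characters in the orbit of $e_\lambda$. Its
real and imaginary parts are $\Gamma$-invariant. So any nonempty product of
operators $\pa_u$ sends $v$ into $\mathfrak g \otimes \C$.

For real $f \in C_c^\infty(\Delta_{4\delta})$ we have
\begin{equation}\label{nash}
 \pa_{f \cos(\lambda \cdot \xi)}^2 + \pa_{f \sin(\lambda \cdot \xi)}^2
 - \pa_f^2 = f^2 \, (\lambda \cdot \pa_\varphi)^2 .
\end{equation}
If $u = \xi_i$ near the support of $f$, then $\pa_u = \pa_{\varphi_i}$ there.
Hence
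\[
 f^2 \, (\lambda \cdot \pa_\varphi)^2 \, Q(\pa_\varphi) \, v
 \ \in \ \mathfrak g \otimes \C
\]
for every polynomial $Q$. Choose $Q$ so that $Q(\pa_\varphi) v = e_\lambda$.
Then $f^2 e_\lambda \in \mathfrak g \otimes \C$.

Every real $f \in C_c^\infty(\Delta_{4\delta})$ is a difference of two such
squares, since $4f = (f+\zeta)^2 - (f-\zeta)^2$ for a cutoff $\zeta$ equal to
$1$ on its support. So $f e_\lambda \in \mathfrak g \otimes \C$. For
$\lambda=0$ this holds by definition. The Fourier series of a Hamiltonian
converges in $C^2$, and the lemma follows. \qed

\subsection{Polynomial twists}

The images of $\Delta$ under the reflections of $\Gamma$ and their products are
disjoint. We may therefore regard each $u \in C_c^\infty(\Delta_{4\delta})$ as
a $\Gamma$-invariant function on $\R^{n-1}$.

\begin{lemma}\label{runge}
 There are real $\Gamma$-invariant polynomials $u_j$ that tend to $u$ in $C^2$
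 on compact subsets of $\R^{n-1}$, and tend to $0$ uniformly on compact subsets
 of $\{ \xi \in \C^{n-1} : |P_a(\xi)| \leqslant 3\delta \}$.
\end{lemma}

{\it Proof}: Let $\chi$ be a smooth function on $\R$, equal to $0$ on
$(-\infty, 3\delta]$ and to $1$ on $[4\delta,\infty)$. Then
$\chi(P_a) \, u = u$. Extend $\chi''$ by zero to the disc
$\{|z| \leqslant 3\delta\}$. The union of this disc with an interval $[-N,N]$
is compact and has connected complement. By Mergelyan's theorem, $\chi''$ is a
uniform limit of polynomials on this union, and by symmetry we may take them
real. Integrate twice from $0$ and let $N$ grow. We obtain real polynomials
$\chi_l$ that tend to $0$ on the disc, and to $\chi$ in $C^2$ on compact
intervals.

By the Weierstrass theorem and averaging, there are real $\Gamma$-invariant
polynomials $p_j$ that tend to $u$ in $C^2$ on compact sets. Put
$u_j := \chi_{l(j)}(P_a) \, p_j$, where $l(j)$ is chosen after $p_j$ and
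sufficiently large. \qed

\subsection{The approximation theorem}

Let $\mathcal S$ be the set of smooth maps $G : Z \to Z$ such that
\begin{itemize}
 \item $G$ commutes with $\Gamma$ and $\sigma$;
 \item $G$ is the identity outside a cocompact set disjoint from $\{P=0\}$;
 \item $G$ restricts to a diffeomorphism of $\R^n \times \Delta$.
\end{itemize}
This set is closed under composition. Each $G \in \mathcal S$ induces a
diffeomorphism of $Y$, also written $G$, which is the identity near
$Y \setminus Y^\circ$. Denote the standard complex structures of $Z$ and $\YC$
by $J_0$.

\begin{proposition}\label{approx}
 For each $g \in \mathcal H$ there is $\delta>0$ with the following property.
 For every cocompact $S \subset Z_a$, there is a sequence $g_j \in \mathcal S$
 such that:
 \begin{itemize}
  \item[(i)] $g_j(Z_a) \subset Z_a$, and $g_j = \id$ on
             $\{ |P_a| \leqslant \delta \}$;
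  \item[(ii)] $g_j \to g$ uniformly on $\R^n \times \Delta$;
  \item[(iii)] $g_j$ is a local diffeomorphism near $S$, and
             $g_j^* J_0 \to J_0$ and $g_j^* \alpha_a \to \alpha_a$ uniformly on
             $S$, with all derivatives.
 \end{itemize}
\end{proposition}

{\it Proof}: Choose $\delta$ so that the finitely many Hamiltonians defining
$g$ are supported over $\Delta_{4\delta}$. Enlarge $S$ so that it contains
$\R^n \times \overline\Delta$ and is invariant under $\Gamma$ and $\sigma$. Put
$S_0 := S \cap \{ |P_a| \leqslant 2\delta \}$. Choose the numbers $s_v$ of
\S 5.2 so small that, in addition,
\begin{equation}\label{small}
 V_v^s(S_0) \subset \{ |P_a| < 3\delta \} \quad \text{for } |s| \leqslant s_v .
\end{equation}
By Lemma \ref{generate} and a diagonal argument, we may assume that $g$ is a
finite product of maps $V_v^{-s} T_u V_v^s$.

In each factor, replace $u$ by the polynomial $u_j$ of Lemma \ref{runge}. The
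product becomes a holomorphic automorphism $\gamma_j$ of $Z_a$, which preserves
$\alpha_a$ and commutes with $\Gamma$ and $\sigma$. It has two further
properties.
\begin{itemize}
 \item $\gamma_j \to g$ in $C^1$ on $\R^n \times \overline\Delta$. The
       $\Gamma$-invariant extension of $u$ does not interfere, because each
       reflected copy of $u$ moves only points over the corresponding copy of
       $\Delta_{3\delta}$.
 \item By (\ref{small}), each factor tends to the identity uniformly on a
       neighborhood of $S_0$. So $\gamma_j \to \id$ near $S_0$, with all
       derivatives by Cauchy's estimates.
\end{itemize}
Fix a smooth function $\zeta : Z_a \to [0,1]$, invariant under $\Gamma$ and
$\sigma$, which has cocompact support in $\{ |P_a| > \delta \}$ and equals $1$
near $S \cap \{ |P_a| \geqslant 2\delta \}$. Using the affine structure of
$Z_a$, set
\[
 g_j := \id + \zeta \, (\gamma_j - \id),
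\]
and extend $g_j$ to $Z$ by the identity. It commutes with $\Gamma$ and
$\sigma$, and (i) holds.

On $\R^n \times \overline\Delta$ we have $g = \id + \zeta \, (g - \id)$, so
$g_j \to g$ in $C^1$ there. This proves (ii). Moreover, $g_j$ is the identity
on a fixed neighborhood of the boundary. So for large $j$ it restricts to a
diffeomorphism of $\R^n \times \Delta$, and $g_j \in \mathcal S$.

Finally, $g_j = \gamma_j$ near $S \cap \{ |P_a| \geqslant 2\delta \}$, where it
preserves $J_0$ and $\alpha_a$ exactly. Near $S_0$, it tends to the identity
with all derivatives. This proves (iii). \qed

%-----------------------------------------------------------------------------

\section{Analytic metrics with weakly mixing geodesic flow}

\subsection{The main theorem}

\begin{theorem}\label{main}
 Let $n \geqslant 2$, $m = \lfloor (n+1)/2 \rfloor$ and $a_0 \in (-1,1)^m$.
 Let $U_R$ be any tube on which $H_{a_0}$ has no zero, and let
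 $\varepsilon > 0$. Then there is an analytic Finsler metric $F$ on $S^n$ with
 the following properties.
 \begin{itemize}
  \item[(1)] The function $H$ of $F$ extends holomorphically to a neighborhood
             of $U_R$, and $|H - H_{a_0}| < \varepsilon$ on $U_R$.
  \item[(2)] $F$ has exactly $2m$ closed geodesics. They are elliptic, and all
             their iterates are nondegenerate.
  \item[(3)] The geodesic flow of $F$ is weakly mixing for the Liouville
             measure.
 \end{itemize}
\end{theorem}

Every sufficiently thin tube is allowed. For the round metric, where $a_0 = 0$,
every tube is allowed. The proof occupies the rest of this section. Fix a
regular value $R' > R$ of $\rho$ such that $H_{a_0}$ has no zero on
$U := U_{R'}$.

\subsection{Admissible pairs}

Let $\Sigma \subset Z$ be the set of all chart values at points of
$U \setminus \{P=0\}$. For $c>0$, let $\Sigma_c$ be the set of chart values at
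points of $U \cap \{ |P| \geqslant c \}$. It is cocompact by Proposition
\ref{chart}(a). By Proposition \ref{chart}(b), each $G \in \mathcal S$ is the
identity near $\Sigma \setminus \Sigma_c$ once $c$ is small.

Call a pair $(a,G) \in (-1,1)^m \times \mathcal S$ {\it admissible} if $H_a$
has no zero on $U$, the map $G$ is a local diffeomorphism at each point of
$\Sigma$, and $G(\Sigma) \subset Z_a$. For such a pair and any chart $\pi$, put
\[
 J := (G \circ \pi)^* J_0, \qquad \beta := (G \circ \pi)^* \alpha_a .
\]
These tensors do not depend on $\pi$, because $G$ commutes with $\Gamma$. Near
$\{P=0\}$ they equal $J_0$ and $\alpha_a$, so they are smooth on all of $U$.
They satisfy:
\begin{itemize}
 \item[(A)] $J$ is an integrable almost complex structure, and $\beta$ is a
            $J$-holomorphic $1$-form;
 \item[(B)] $\sigma^* J = -J$ and $\sigma^* \beta = \bar\beta$;
 \item[(C)] $\beta$ agrees with $\alpha_a$ to infinite order along
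            $\mathcal O$.
\end{itemize}
On $Y$ we have $\beta = G^* \alpha_a$. Thus the Reeb flow of $\beta|_Y$ is
conjugate to the geodesic flow of the navigation metric $F_a$. For fixed $G$,
admissibility is an open condition on $a$, and $\beta \in C^\infty(U)$ depends
continuously on $a$. Both facts follow from the cocompactness of $G(\Sigma_c)$.

Take the closure, in the $C^\infty(U)$ topology, of the set of triples
$(a,J,\beta)$ that come from admissible pairs. Let $\mathcal X$ be its
intersection with a small open neighborhood of $(a_0, J_0, \alpha_{a_0})$. Then
$\mathcal X$ is a nonempty Baire space. Properties (A)--(C) pass to limits, so
they hold throughout $\mathcal X$. For each element of $\mathcal X$, the
restriction $\beta|_Y$ is a real contact form. Denote its Reeb flow by $\Phi_s$
and its normalized volume by $\nu$.

The admissible triples with rational $a$ are dense in $\mathcal X$, and so are
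those with nonresonant $a$.

\subsection{Counting the closed geodesics}

Let $\mathcal N_k \subset \mathcal X$ be defined by the condition
\[
 \Phi_s(y) \ne y \quad \text{whenever} \quad
 1/k \leqslant s \leqslant k \ \text{ and } \
 \operatorname{dist}(y,\mathcal O) \geqslant 1/k .
\]
It is open. By Lemma \ref{katok} it contains all admissible triples in
$\mathcal X$ with nonresonant $a$, so it is dense. Nonresonance of $a$ is
likewise a countable intersection of open dense conditions.

Suppose a triple lies in every $\mathcal N_k$ and has nonresonant $a$. Then all
periodic orbits of $\Phi_s$ lie in $\mathcal O$. By (C), the $2m$ circles of
$\mathcal O$ are periodic orbits, with the same linearized flow as for
$\alpha_a$. Hence the Reeb flow has property (2) for a residual set of triples.

\subsection{Weak mixing}

Let $\eta_1, \eta_2, \dots$ be dense in $C^0(Y,\R)$. Let
$\mathcal M_k \subset \mathcal X$ be the open set of triples for which some
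$s \in \R$ satisfies
\begin{equation}\label{wm}
 \Big| \int (\eta_i \circ \Phi_s) \, \eta_l \, d\nu
       - \int \eta_i \, d\nu \int \eta_l \, d\nu \Big| < \frac1k
 \qquad \text{for all } i, l \leqslant k .
\end{equation}
We claim that $\mathcal M_k$ is dense. Start from an admissible pair $(a,G)$
with $a$ rational, whose triple lies in $\mathcal X$.
\begin{itemize}
 \item Apply Lemma \ref{mix} to the functions $\eta_i \circ G^{-1}$,
       $i \leqslant k$, with error $1/k$. This gives $\kappa \in \mathcal H$.
       Let $\delta$ be the number that Proposition \ref{approx} assigns to
       $g := \kappa^{-1}$.
 \item Choose $c$ so small that $G = \id$ and $|P_a| < \delta$ near
       $\Sigma \setminus \Sigma_c$. This is possible because $|H_a|$ has a
       positive lower bound on $U$. Apply Proposition \ref{approx} with
       $S := G(\Sigma_c)$, and put $G_j := g_j \circ G$.
 \item By (i) and (iii), the pairs $(a,G_j)$ are admissible and their triples
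       converge to that of $(a,G)$. Indeed, the tensors are unchanged where
       $|P| < c$, and they converge with all derivatives on the compact set
       $U \cap \{ |P| \geqslant c \}$.
 \item By (ii), $g_j^{-1} \to \kappa$ uniformly on $Y$. Substitute
       $z = G_j(y)$ in the integrals of (\ref{wm}). For large $j$, we find that
       (\ref{wm}) holds with $\nu = G_j^* \nu_a$ and with $G_j^{-1} \tau G_j$
       in place of $\Phi_s$.
 \item Fix such a $j$, and change the wind to a nonresonant $a'$ very close to
       $a$. Then $(a',G_j)$ is admissible, and its triple and its measure are
       close to those of $(a,G_j)$. By Lemma \ref{katok}, its Reeb flow comes
       arbitrarily close to $G_j^{-1} \tau G_j$. So its triple lies in
       $\mathcal M_k$.
\end{itemize}
This proves the claim.

For a triple in $\bigcap \mathcal M_k$, there are times $s_k$ such that
$\langle f \circ \Phi_{s_k}, f \rangle \to 0$ for every $f \in L^2(\nu)$ of
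mean zero. An eigenfunction satisfies
$|\langle f \circ \Phi_s, f \rangle| = \|f\|^2$ for all $s$. So the only
eigenfunctions are the constants, and the flow is weakly mixing.

\subsection{Return to the sphere}

By Baire's theorem, there are triples arbitrarily close to
$(a_0, J_0, \alpha_{a_0})$ whose Reeb flows have both properties (2) and (3).
They satisfy (A) and (B). By Lemma \ref{straight} of the Appendix, a
diffeomorphism of $Y$ carries $\beta|_Y$ to $\alpha/H$, where $H$ is
holomorphic near $U_R$, real on $Y$, and as close as we wish to $H_{a_0}$ on
$U_R$. By Cauchy's estimates, $H$ is $C^2$-close to $H_{a_0}$ on $Y$. According
to \S 2.1 it defines an analytic Finsler metric, whose geodesic flow is
conjugate to $\Phi_s$. This proves Theorem \ref{main}. \qed

%-----------------------------------------------------------------------------

\section{Discussion}

\subsection{Constant curvature versus pinched curvature}

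Every Finsler metric of constant flag curvature $1$ on $S^n$ has a Liouville
integrable geodesic flow, and for $n=2$ that flow is conjugate to the flow of
some $F_a$ \cite{BFIMZ}. Neither conclusion survives under pinching, even for
analytic metrics with as few closed geodesics as Katok's.

\begin{corollary}
 For every $n \geqslant 2$ and $0<c<1$, the sphere $S^n$ carries an analytic
 Finsler metric with flag curvature in $(c,1]$ and with exactly
 $2\lfloor (n+1)/2 \rfloor$ closed geodesics, whose geodesic flow has a dense
 forward orbit. In particular, the flow has no nonconstant continuous integral
 on the unit sphere bundle, and its elliptic periodic orbits are all Lyapunov
 unstable.
\end{corollary}

{\it Proof}: Take $a_0 = 0$ in Theorem \ref{main}. As $\varepsilon \to 0$, the
metrics converge smoothly to the round one, so their flag curvatures tend to
$1$. Now rescale. Ergodicity for a measure of full support gives a dense
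forward orbit. \qed

\subsection{Projective spaces}

Sections 4--6 and 8 use only Lemma \ref{katok}, Proposition \ref{chart}, and
the realization of $\YC$ as a closed $\sigma$-invariant submanifold of some
$\C^N$, with $\rho$ the squared norm. These ingredients pass to two quotients.

\subsubsection{Real projective spaces}

Divide $\YC$ by $(w,w^*) \mapsto (-w,-w^*)$, and embed the quotient by
$(w \otimes w, w^* \otimes w^*)$. The charts descend by item (1) of \S 3.3, and
the lattice $\Lambda$ becomes larger. The proof of Lemma \ref{katok} is
unchanged.

\subsubsection{Complex projective spaces}

Take $n = 2m-1$ with $m \geqslant 3$, and restrict to $\sum \mu_k = 0$. There
$\sum C_k C_k^* = \sum D_k D_k^* = \frac12$. The complexified Hopf action
multiplies $C_k, D_k^*$ by $t$ and $D_k, C_k^*$ by $t^{-1}$. It is free on this
level set, and $\alpha$ descends to a contact form on the quotient. The
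matrices $(2C_jD_k)$ and $(2C_j^*D_k^*)$ identify the quotient with the closed
manifold of pairs of traceless matrices of rank one whose entrywise pairing is
$1$. Its real points form the unit cotangent bundle of the Fubini--Study metric
on $\C P^{m-1}$.

In the charts, the Hopf action is translation along $e := \sum \pa_{\psi_k}$.
So the charts descend, with $q$ taken modulo $\C e$ and $I$ restricted to
$e \cdot I = 0$. Proposition \ref{chart} holds with the images of $\Lambda_0$,
$\Lambda$ and $\mathfrak t$, and with the corresponding slice of $\Delta$.

Under the wind $W_a$, the entry $C_jD_k$ rotates with frequency
$2 + a_j - a_k$. A traceless matrix of rank one is not diagonal. So for
nonresonant $a$, an orbit is periodic exactly when the matrix has a single
nonzero entry, which is off the diagonal. This gives $m(m-1)$ circles, all
contained in $\{P=0\}$. Near the circle of the entry $(j,k)$, the other entries
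of row $j$ and column $k$, except $(k,k)$, parametrize a transversal. The
return map rotates each of them irrationally. Thus Lemma \ref{katok} holds with
$m(m-1)$ circles.

\begin{proposition}
 Theorem \ref{main} holds for navigation under the winds $W_a$ on $\R P^n$,
 with $2\lfloor (n+1)/2 \rfloor$ closed geodesics, and on $\C P^{m-1}$, with
 $m(m-1)$ closed geodesics.
\end{proposition}

We have not treated the quaternionic projective spaces or the Cayley plane. For
them an analog of Proposition \ref{chart} would be needed.

%-----------------------------------------------------------------------------

\section{Appendix: Some complex analysis}

We use the Newlander--Nirenberg theorem and the following two standard facts;
see \cite[Chapters I and VIII]{De}.
\begin{itemize}
 \item {\it H\"ormander's estimate.} Let $(\Omega,\omega)$ be a K\"ahler
  manifold with a smooth plurisubharmonic exhaustion function. Let $\phi$ be
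  smooth, with $i\pa\bar\pa\phi + \mathrm{Ric}(\omega) \geqslant \omega$. Then
  each $\bar\pa$-closed $(0,1)$-form $f$ with $\int |f|^2 e^{-\phi} < \infty$
  equals $\bar\pa u$ for some $u$ with
  $\int |u|^2 e^{-\phi} \leqslant \int |f|^2 e^{-\phi}$.
 \item {\it Tubular neighborhoods.} A closed complex submanifold of $\C^N$ is a
  holomorphic retract of a neighborhood. The retraction is built from a
  holomorphic splitting of the normal sequence. If the submanifold is
  $\sigma$-invariant, we can average the splitting, and the retraction then
  commutes with $\sigma$.
\end{itemize}

\begin{lemma}\label{straight}
 Let $U_R \subset U$ be as in \S 6.1, and let $\varepsilon>0$. Suppose
 $(J,\beta)$ satisfies {\rm (A)} and {\rm (B)}, and is sufficiently close to
 $(J_0, \alpha_{a_0})$ in $C^\infty(U)$. Then a diffeomorphism of $Y$ pulls
 $\beta|_Y$ back to $\alpha/H$, where $H$ is $J_0$-holomorphic near $U_R$, real
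 on $Y$, and satisfies $|H - H_{a_0}| < \varepsilon$ on $U_R$.
\end{lemma}

{\it Proof}: Fix $R < R_2 < R_1 < R'$. In what follows, ``small'' and ``close''
refer to the limit $(J,\beta) \to (J_0,\alpha_{a_0})$.
\begin{itemize}
 \item The structure $J$ makes $\Omega := \{ \rho < R' \}$ a complex manifold,
  on which $\rho$ is still strictly plurisubharmonic. The function
  $-\log(R' - \rho)$ is a plurisubharmonic exhaustion. H\"ormander's estimate
  applies with $\omega = i \pa_J \bar\pa_J \rho$ and $\phi = N\rho$, for a
  constant $N$ independent of $J$.

 \item Let $z : \Omega \to \C^{2n+2}$ be the inclusion. The form
  $\bar\pa_J z$ is small with all derivatives. So $\bar\pa_J u = \bar\pa_J z$
  has a solution that is small in $L^2$. By interior elliptic estimates, which
  are uniform in $J$, this $u$ is $C^1$-small on $U_{R_1}$.

 \item Average the $J$-holomorphic map $z-u$ with
  $\sigma \circ (z-u) \circ \sigma$, and retract the result to $\YC$. We get an
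  embedding $\Psi : U_{R_1} \to \YC$ that is $C^1$-close to the inclusion,
  commutes with $\sigma$, and carries $J$ to $J_0$. It maps $Y$ onto $Y$. The
  form $\beta' := \Psi_* \beta$ is $J_0$-holomorphic near $U_{R_2}$, real on
  $Y$, and uniformly close to $\alpha_{a_0}$.

 \item Apply Gray's argument to
  $\beta_s := \alpha_{a_0} + s(\beta' - \alpha_{a_0})$, $0 \leqslant s
  \leqslant 1$. On a slightly smaller tube these are holomorphic contact forms.
  There is a unique vector field $X_s \in \ker \beta_s$ with
  $\iota_{X_s} d\beta_s = -\dot\beta_s$ on $\ker \beta_s$. It is holomorphic,
  $\sigma$-invariant and small. Its time-one map $\Xi$ is therefore defined
  near $U_R$, is close to the identity, and preserves $Y$. The form
  $\Xi^* \beta'$ has the same kernel as $\alpha$ and is close to
  $\alpha/H_{a_0}$. So it equals $\alpha/H$, with $H$ as stated.
\end{itemize}
The required diffeomorphism is the restriction of $\Psi^{-1} \circ \Xi$ to $Y$.
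\qed

%-----------------------------------------------------------------------------

\begin{thebibliography}{BFIMZ}

\bibitem[AK70]{AK70} D.~V. Anosov and A.~B. Katok, {\it New examples in smooth
ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. {\bf 23}
(1970), 1--35.

\bibitem[BK19]{BK19} S. Banerjee and P. Kunde, {\it Real-analytic AbC
constructions on the torus}, Ergodic Theory Dynam. Systems {\bf 39} (2019).

\bibitem[BRS04]{BRS04} D. Bao, C. Robles and Z. Shen, {\it Zermelo navigation
on Riemannian manifolds}, J. Differential Geom. {\bf 66} (2004), 377--435.

\bibitem[B22]{B22} P. Berger, {\it Analytic pseudo-rotations},
arXiv:2210.03438.

\bibitem[B24]{B24} P. Berger, {\it Analytic pseudo-rotations II: a principle
for spheres, disks and annuli}, preprint, 2024.

\bibitem[BT22]{BT22} P. Berger and D. Turaev, {\it Generators of groups of
Hamiltonian maps}, preprint, 2022.

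\bibitem[BFIMZ]{BFIMZ} R.~L. Bryant, P. Foulon, S. Ivanov, V.~S. Matveev and
W. Ziller, {\it Geodesic behavior for Finsler metrics of constant positive flag
curvature on $S^2$}, arXiv:1710.03736.

\bibitem[BGR26]{BGR26} K. Burns, T. Gedeon and Y. Ruan, {\it A smooth
Riemannian metric on an arbitrary product of spheres with Bernoulli geodesic
flow}, arXiv:2610.30464.

\bibitem[BG89]{BG89} K. Burns and M. Gerber, {\it Real analytic Bernoulli
geodesic flows on $S^2$}, Ergodic Theory Dynam. Systems {\bf 9} (1989), 27--45.

\bibitem[D25]{D25} Y. Delaporte, {\it Analytic pseudo-rotations displaying
ergodicity or emergence on the sphere and disk}, arXiv:2507.13029.

\bibitem[D26]{D26} Y. Delaporte, {\it Analytic symplectomorphisms displaying
minimal ergodicity on the sphere, cylinder and disk}, arXiv:2603.06053.

\bibitem[De]{De} J.-P. Demailly, {\it Complex Analytic and Differential
Geometry}, online book, 2012.

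\bibitem[FH77]{FH77} A. Fathi and M. Herman, {\it Existence de
diff\'eomorphismes minimaux}, Ast\'erisque {\bf 49} (1977), 37--59.

\bibitem[FK04]{FK04} B. Fayad and A. Katok, {\it Constructions in elliptic
dynamics}, Ergodic Theory Dynam. Systems {\bf 24} (2004), 1477--1520.

\bibitem[FK14]{FK14} B. Fayad and A. Katok, {\it Analytic uniquely ergodic
volume preserving maps on odd spheres}, Comment. Math. Helv. {\bf 89} (2014),
963--977.

\bibitem[H98]{H98} M. Herman, {\it Some open problems in dynamical systems},
Proceedings of the International Congress of Mathematicians (Berlin, 1998),
Vol.~II, 797--808.

\bibitem[K73]{K73} A.~B. Katok, {\it Ergodic perturbations of degenerate
integrable Hamiltonian systems}, Math. USSR-Izv. {\bf 7} (1973), 535--571.

\bibitem[N54]{N54} J. Nash, {\it $C^1$ isometric imbeddings}, Ann. of Math.
{\bf 60} (1954), 383--396.

\bibitem[T81]{T81} A. Thimm, {\it Integrable geodesic flows on homogeneous
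spaces}, Ergodic Theory Dynam. Systems {\bf 1} (1981), 495--517.

\bibitem[Zi83]{Zi83} W. Ziller, {\it Geometry of the Katok examples}, Ergodic
Theory Dynam. Systems {\bf 3} (1983), 135--157.

\end{thebibliography}

\end{document}
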